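\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage{fullpage}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\inprod}[1]{\left\langle #1 \right\rangle}
\newcommand{\br}{\underline{R}}
\newcommand{\MM}[1]{\underline{R}\langle #1\rangle}
\DeclareMathOperator*{\E}{\mathbb{E}}
\let\Pr\relax
\DeclareMathOperator*{\Pr}{\mathbb{P}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nnz}{nnz}

\begin{document}

\title{Running Time Lower Bounds for Subspace Embeddings\\ and Their Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

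\begin{abstract}
A {\em subspace embedding} of $A\in\R^{n\times d}$ is a matrix $B\in\R^{m\times d}$ with $\|Bx\|_2=(1\pm\eps)\|Ax\|_2$ for all $x$. Nelson and Nguyen showed that an oblivious linear map producing one with probability $1-\delta$ needs $m=\Omega(\nu)$ rows, where $\nu=\min\{n,(d+\log(1/\delta))/\eps^2\}$. We prove that $\nu$ is a threshold for all algorithms. For an absolute constant $c>0$, any randomized real RAM algorithm that outputs an embedding with $m\le c\nu$ rows needs, up to a constant factor, as many operations as the border rank of multiplying a $\nu\times d$ matrix by a $d\times d$ matrix. This is essentially what it costs to sketch and then factor the sketch. We obtain corresponding bounds for leverage scores, multiple-response regression and low rank approximation, each with the dependence on $\eps$ given by sketching. All four follow from one lifting theorem: on a suitable family of inputs, any algorithm cheaper than matrix multiplication behaves like a small linear sketch of a hidden Gaussian matrix.
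\end{abstract}

\section{Introduction}

Given $A\in\R^{n\times d}$ and $\eps>0$, we call $B\in\R^{m\times d}$ a {\em subspace embedding} of $A$ if
\begin{equation}\label{eq:se}
\forall x\in\R^d,\quad (1-\eps)\|Ax\|_2\le\|Bx\|_2\le(1+\eps)\|Ax\|_2 .
\end{equation}
An {\em oblivious subspace embedding (OSE)} is a random matrix $\Pi$, drawn without looking at $A$, such that $B=\Pi A$ satisfies \eqref{eq:se} with probability at least $1-\delta$.

Starting with Sarl\'os \cite{Sar06}, OSEs have led to fast algorithms for regression, low rank approximation and leverage scores \cite{CW09,CW13,DMMW12,CSWZ23,CDDR24}. A typical algorithm has two phases. It first computes $\Pi A$, in time close to the number $\nnz(A)$ of non-zero entries of $A$. It then runs dense linear algebra on $\Pi A$, at a cost that grows with the number of rows of $\Pi$. Nelson and Nguyen \cite{NN14} proved that the optimal number of rows is $\Theta(\nu)$, where
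\begin{equation}\label{eq:nu}
\nu=\min\{n,\ (d+\log(1/\delta))/\eps^2\}.
\end{equation}
This number of rows is now attained in time $O(\nnz(A)\log(d/\delta)/\eps)$ \cite{Hei26}, and for $\delta=0.01$ also in time $O(nd\log n)$ \cite{Yan26}. Li and Woodruff \cite{LW16} extended the lower bound to sketches that take arbitrary linear measurements of the entries of $A$.

These lower bounds restrict one technique, and do not say that the second phase has to be expensive. An algorithm that may look at $A$ can output an embedding with just $d$ rows, for instance a Cholesky factor of $A^TA$. The known way to do this with distortion $\eps$ is to sketch down to $O(\nu)$ rows and multiply the sketch by its transpose. One would like to know whether this product can be avoided. Some factors of $1/\eps$ in sketching algorithms are indeed artifacts: for least squares with one right-hand side, preconditioning replaces them by $\log(1/\eps)$ \cite{CW13}. Nelson and Nguyen pointed to leverage scores as a problem for which the dependence on $\eps$ had to be understood.

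Less is known about running time lower bounds. Several {\em exact} problems are as hard as matrix multiplication in algebraic models. They include computing the determinant \cite{BS83}, a basis of the kernel \cite{BKL91}, or any non-zero polynomial in a determinantal ideal \cite{AF22,And22}, and deterministically verifying a product \cite{Che26}. For approximate problems there are reductions from triangle detection to spectral sums and effective resistances at inverse polynomial accuracy \cite{MNSUW18,DKS23}, and from rank to approximate linear systems \cite{BV21}. We are not aware of earlier running time lower bounds that match the dependence on $\eps$ for any of the problems below.

We prove such bounds for randomized algorithms that use real arithmetic, square roots and comparisons. Write $\MM{a,b,c}$ for the border rank of multiplying an $a\times b$ matrix by a $b\times c$ matrix. This quantity has the same exponents as the number of operations needed for the product.

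\paragraph{Our contribution I:} Any algorithm that outputs a subspace embedding with at most $c\nu$ rows, or a $(1\pm\eps)$ spectral approximation to $A^TA$ when $d\le c\nu$, needs $\Omega(\MM{\nu,d,d})$ multiplications, divisions and square roots (Theorem~\ref{thm:embed}). With $C\nu$ rows an OSE needs only linear operations. The OSE dimension \eqref{eq:nu} is thus, in both $\eps$ and $\delta$, the point at which the problem becomes as hard as matrix multiplication. For example, take $\eps=d^{-\beta}$, $n=d/\eps^2$ and $\delta=0.01$. Then the complexity of computing an embedding with $d$ rows is $d^{\omega(1+2\beta,1,1)\pm o(1)}$, where $\omega(\cdot,\cdot,\cdot)$ is the rectangular matrix multiplication exponent.

\paragraph{Our contribution II:} Approximating all leverage scores within $1\pm\eps$ needs
$$\Omega\big(\MM{n,\ d,\ \min\{d,\ \eps^{-2}\log(n/\delta)\}}\big)$$
operations (Theorem~\ref{thm:lev}). This is the cost of multiplying $A$ by a matrix with the Johnson-Lindenstrauss number of columns, which is what the known algorithms do.

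\paragraph{Our contribution III:} For $n$ large enough, $(1+\eps)$-approximate regression with $d$ right-hand sides needs $\Omega(\MM{d/\eps,d,d})$ operations (Theorem~\ref{thm:reg}). Finding a $(1+\eps)$-approximate rank-$r$ projection in Frobenius norm needs $\Omega(\MM{r/\eps^2,r,r})$ operations (Theorem~\ref{thm:lra}). The two different powers of $\eps$ are again the ones given by sketching.

\bigskip

Our proofs hide a Gaussian matrix $U$ in the input as $Z=XY+tU$, where $X,Y$ are given as well and $t\to0$. Extracting $U$ would require the product $XY$. We show that an algorithm too cheap to compute this product behaves, in the limit, like a linear sketch of $U$. Its behavior is constant on affine subspaces of small codimension, and conditioned on its subspace $U$ is still Gaussian (Theorem~\ref{thm:lift}). The four lower bounds then become statements about Gaussian matrices.

The statement of the lifting theorem is reminiscent of the reduction from turnstile algorithms to linear sketches in \cite{LNW14}, but the proof is different. It borrows the use of derivatives and degenerations to expose matrix multiplication from \cite{BS83,BKL91,AF22,And22}, and Borel-fixed subspaces from work on border rank such as \cite{LM17}. It also uses the classical fact that gradient maps of constant rank have flat level sets \cite{HN59}.

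Two limitations should be kept in mind. First, the bounds are relative to the cost of matrix multiplication, whose true value is unknown. Second, the hard inputs are arbitrarily ill-conditioned. Some such feature is unavoidable in our model, since a computation tree can read the leading bits of its input by comparisons and look up the answer. The theorems therefore concern operation counts that do not depend on the condition number, which is how sketching algorithms are normally stated. They make no claim about bit complexity.

\subsection{Notation and model}

We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_F$ for the Frobenius norm and $\|\cdot\|_*$ for the nuclear norm. For matrices, $\inprod{A,B}=\tr(A^TB)$, and $(A;B)$ is $A$ stacked above $B$. Logarithms are natural. The letters $c,C$ denote positive absolute constants. In Theorems~\ref{thm:embed}, \ref{thm:lev}, \ref{thm:reg} and \ref{thm:lra} we assume that $0<\delta\le1/3$, that $\eps$ is below a sufficiently small absolute constant, and that $d$ and $r$ are above a sufficiently large one.

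A {\em computation tree} is a finite tree with three kinds of internal nodes. A {\em linear} node computes an affine combination, with arbitrary real coefficients, of inputs and earlier results. A {\em nonlinear} node computes a product, a quotient or a square root of these. A {\em test} branches on the sign ($<0$, $=0$ or $>0$) of one of them. Each leaf names its outputs. The {\em cost} of the tree is the maximum number of nonlinear nodes on a path, so linear nodes and tests are free. An {\em algorithm of cost $T$} is a distribution over trees of cost at most $T$, for which the event of success is jointly measurable in the tree and the input. A randomized real RAM program with these operations and worst-case running time $T$ unrolls into such an algorithm.

The {\em border rank} $\br(\mathcal T)$ of a trilinear form $\mathcal T$ is the least $\rho$ such that $\mathcal T$ is a limit of sums of $\rho$ products of three complex linear forms. The condition $\br(\mathcal T)\le\rho$ is Zariski closed, and linear substitutions do not increase border rank. We let $\MM{a,b,c}$ be the border rank of $(w,\xi,\eta)\mapsto\inprod{w,\xi\eta}$, where $\xi$ is $a\times b$ and $\eta$ is $b\times c$. Non-integer arguments are rounded up. This function is symmetric, monotone, and at least $\max\{ab,(abc)^{\omega/3}\}$, where $\omega$ is the exponent of square matrix multiplication \cite[Ch.~15, 20]{BCS97}. Splitting matrices into blocks shows that it changes by a bounded factor when $a,b,c$ do.

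\section{Lifting theorem}\label{sec:lift}

Fix positive integers $p,q,k$, put $N=pk$, and identify $\R^{p\times k}$ with $\R^N$. In this section trees take inputs $X\in\R^{p\times q}$, $Y\in\R^{q\times k}$ and $Z\in\R^{p\times k}$. The coefficients of their linear nodes may be Laurent polynomials in a parameter $t>0$. We run them on
$$Z=XY+tU,$$
and regard everything they compute as a function of $\theta=(X,Y,U)$ and $t$.

Since $4xy=(x+y)^2-(x-y)^2$, we may assume that a tree of cost $T$ has at most $3T$ nonlinear nodes on each path, each applying one of $y^2$, $1/y$, $\sqrt y$ to an earlier result $y$. By inserting tests we may also assume that $1/y$ is applied only to $y\ne0$, and $\sqrt y$ only to $y>0$.

One application has to examine the output in a basis that depends on $Y$. We therefore let each leaf carry a list of {\em probes}. A probe is an expression $\sum_j\pi_j(Y)g_j$, where the $g_j$ are outputs and the $\pi_j$ are polynomials. Probes are not charged for. The {\em values} of a path are the inputs, the results of its nodes, and its probes.

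\subsection{Expansions in $t$}

Call $\theta$ {\em regular} if there are a neighborhood $\cN$ of $\theta$, an integer $e\ge1$ and $\tau_0>0$ such that the following hold for all $\theta'\in\cN$ and all $t=\tau^e$ with $0<\tau<\tau_0$.
\begin{itemize}
\item The tree follows one and the same path.
\item Each value of this path is either identically zero or equal to $\tau^ah(\theta',\tau)$, where $a$ is an integer and $h$ is real analytic and nowhere zero on $\cN\times(-\tau_0,\tau_0)$.
\end{itemize}
In the latter case we call $a/e$ the {\em order} of the value and $h(\cdot,0)$ its {\em leading coefficient}. Neither depends on the choice of $e$.

\begin{lemma}\label{lem:regular}
The regular points form an open set of full measure.
\end{lemma}
\begin{proof}
Openness is clear. We show by induction on $j$ that almost every point satisfies the definition for the first $j$ steps of the computation, counting inputs and probes as steps. Suppose it holds for $j$ steps on a ball $\cN$. Countably many such balls cover almost all points, so it suffices to work in $\cN$.

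A test has a constant outcome on $\cN$. The reciprocal of $\tau^ah$ has the required form, and so does its square root after we replace $\tau$ by $\tau^2$. Any other value is a polynomial in $\theta$, $\tau^{\pm1}$ and earlier values, and is therefore a power of $\tau$ times an analytic function. If it is not identically zero, consider the first coefficient of its expansion in $\tau$ that does not vanish identically on $\cN$. This coefficient is analytic, so its zero set has measure zero. At every other point of $\cN$ the definition holds for $j+1$ steps.
\end{proof}

A computation can break down only where a leading coefficient vanishes. The next lemma uses this to turn local information into global information.

\begin{lemma}\label{lem:cont}
Let $\theta=(X,Y,U)$ be regular and let $K\subseteq\R^N$ be a linear subspace. Suppose that, with $X,Y$ fixed, all leading coefficients are constant on a neighborhood of $U$ in $U+K$. Then for every $H\in K+iK$ the leading coefficients continue holomorphically to a complex neighborhood of the segment from $\theta$ to $(X,Y,U+H)$. If $H\in K$, then every point of the segment is regular, with the same path, orders and leading coefficients as $\theta$.
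\end{lemma}
\begin{proof}
We show by induction along the path that each function $h$ extends holomorphically, without zeros, to $\cN'\times\{|\tau|<\tau_1\}$, and that $h(\cdot,0)$ is constant on the segment. Here $\cN'$ is a convex complex neighborhood of the segment, and both $\cN'$ and $\tau_1$ may shrink at each step.

For a reciprocal or a square root this is immediate, since the function $h$ of the argument has no zeros on a convex domain. Any other value is a polynomial in $\theta$, $\tau^{\pm1}$ and earlier values, so it extends as a power of $\tau$ times a holomorphic function. Those coefficients of its expansion in $\tau$ that vanish near $\theta$ vanish on all of $\cN'$, by the identity theorem. So either the value is identically zero or its function $h$ extends. By hypothesis $h(\cdot,0)$ is constant near $U$ on $U+K$, and hence near $U$ on $U+(K+iK)$. It therefore equals $h(\theta,0)\neq0$ on the whole segment. By compactness we can shrink the domain so that $h$ has no zeros.

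At real points the extended functions are real and do not change sign. So if $H$ is real, every test has the same outcome along the segment as at $\theta$, and the extended functions are the values the tree computes there.
\end{proof}

\subsection{Derivatives and border rank}

For a subspace $W\subseteq\C^{p\times k}$, let $\mathcal T_W$ be the trilinear form $\inprod{w,\xi\eta}$ with $w\in W$, $\xi\in\C^{p\times q}$ and $\eta\in\C^{q\times k}$. It represents the task of computing $\dim W$ linear measurements of a matrix product.

\begin{lemma}\label{lem:borel}
If $0<\gamma\le1$ and $\dim W\ge\gamma N/2$, then $\br(\mathcal T_W)\ge(\gamma^2/25)\,\MM{p,q,k}$.
\end{lemma}
\begin{proof}
Consider the subspaces $W'$ with $\dim W'=\dim W$ and $\br(\mathcal T_{W'})\le\br(\mathcal T_W)$. They form a non-empty Zariski closed subset of a Grassmannian, invariant under $W'\mapsto G_1W'G_2$ for invertible $G_1,G_2$. Borel's theorem states that a connected solvable algebraic group acting on a non-empty projective variety has a fixed point \cite[Theorem 10.4]{Bor91}. So some such $W'$ is fixed by all upper triangular $G_1$ and lower triangular $G_2$. The diagonal matrices force $W'$ to be spanned by matrix units $e_ie_j^T$. The triangular ones force it to contain, along with $e_ie_j^T$, every $e_{i'}e_{j'}^T$ with $i'\le i$ and $j'\le j$.

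Let $a=\lceil\gamma p/4\rceil$ and $b=\lceil\gamma k/4\rceil$. If $e_ae_b^T\notin W'$, then $\dim W'\le(a-1)k+(b-1)p<\gamma N/2$, a contradiction. So $W'$ contains a full $a\times b$ block, and $\br(\mathcal T_{W'})\ge\MM{a,q,b}$. Finally, a $p\times k$ matrix is covered by $\lceil4/\gamma\rceil^2\le25/\gamma^2$ blocks of this size.
\end{proof}

\begin{lemma}\label{lem:rank}
Let $\theta$ be regular, and suppose its path has $s$ nonlinear nodes. Let $c_l$ be the leading coefficients of its non-zero values $g_l$, viewed as functions of $U$, and let $z_l$ be any real numbers. Let $W$ be spanned by the gradients $\nabla c_l(U)$ of all values that are not probes, together with the range of the Hessian $H=\sum_lz_l\nabla^2c_l(U)$, where the sum includes the probes. Then $\br(\mathcal T_W)\le3s$.
\end{lemma}
\begin{proof}
Fix a small $t$, and give the tree the input
\begin{equation}\label{eq:perturb}
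\Big(X+\sqrt t\,\xi,\quad Y+\sqrt t\,\eta,\quad XY+tU+\sqrt t\,(\xi Y+X\eta)+t\zeta\Big).
\end{equation}
This is an {\em affine} function of $(\xi,\eta,\zeta)$. It corresponds to the point $\theta'=(X+\sqrt t\,\xi,\ Y+\sqrt t\,\eta,\ U+\zeta-\xi\eta)$, so the tree follows the path of $\theta$ when $(\xi,\eta,\zeta)$ is near $0$. Let $G_l(\xi,\eta,\zeta)$ be the value $g_l$ on this input, divided by $t$ raised to its order. Then $G_l=h_l(\theta',\tau)$, and so as $t\to0$,
$$G_l(\xi,\eta,\zeta)\longrightarrow c_l(U+\zeta-\xi\eta)$$
together with all derivatives at $0$. Define a form that is trilinear in $(y,\zeta)$, $\xi$ and $\eta$ by
$$\mathcal T_t=\sum_{l\text{ not a probe}}y_l\,\nabla^2G_l(0)[\xi,\eta]+\sum_lz_l\,\nabla^3G_l(0)[\zeta,\xi,\eta].$$
Its limit is $-\inprod{\sum_ly_l\nabla c_l+H\zeta,\ \xi\eta}$, from which $\mathcal T_W$ is obtained by a linear substitution. It therefore suffices to write each $\mathcal T_t$ as a sum of $3s$ products of linear forms.

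Let $\ell_1,\ldots,\ell_s$ be the differentials at $0$, with respect to $(\xi,\eta,\zeta)$, of the arguments of the nonlinear nodes. We claim that every value $g$ other than a probe satisfies
\begin{equation}\label{eq:derivs}
\nabla^2g=\sum_{u=1}^s\alpha_u\,\ell_u\otimes\ell_u,\qquad \nabla^3g=\sum_{u=1}^s\mathrm{Sym}(\ell_u\otimes\ell_u\otimes m_u)
\end{equation}
for some scalars $\alpha_u$ and linear forms $m_u$. Here $\mathrm{Sym}$ sums over the three positions of the last factor. Inputs satisfy \eqref{eq:derivs} because \eqref{eq:perturb} is affine, and linear nodes preserve it. If the $u$th nonlinear node computes $\varphi(g)$, the chain rule gives
\begin{align*}
\nabla^2\varphi(g)&=\varphi''\,\ell_u\otimes\ell_u+\varphi'\,\nabla^2g,\\
\nabla^3\varphi(g)&=\varphi'''\,\ell_u\otimes\ell_u\otimes\ell_u+\varphi''\,\mathrm{Sym}(\nabla^2g\otimes\ell_u)+\varphi'\,\nabla^3g,
\end{align*}
and the claim follows by induction.

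A probe is a sum of terms $\pi g$ in which $\pi$ depends only on $\eta$. For such a term,
$$\nabla^3(\pi g)[\zeta,\xi,\eta]=\pi\,\nabla^3g[\zeta,\xi,\eta]+\nabla\pi[\eta]\,\nabla^2g[\zeta,\xi].$$
Collecting terms by $u$, we obtain linear forms $m_u,m_u',m_u''$ with
$$\mathcal T_t=\sum_{u=1}^s\Big(m_u(y,\zeta)\,\ell_u(\xi)\,\ell_u(\eta)+\ell_u(\zeta)\,m_u'(\xi)\,\ell_u(\eta)+\ell_u(\zeta)\,\ell_u(\xi)\,m_u''(\eta)\Big).\qedhere$$
\end{proof}

\subsection{From trees to sketches}

A {\em $\gamma$-sketch} is a measurable partition of a full-measure subset of $\R^N$ into affine subspaces, called {\em fibers}, with the following two properties.
\begin{itemize}
\item Every fiber has codimension at most $\gamma N$.
\item Let $U$ be standard Gaussian, and write its fiber as $U_0+K$ with $U_0\perp K$. Conditioned on the fiber, $U-U_0$ is standard Gaussian on $K$.
\end{itemize}
The level sets of a linear map of rank at most $\gamma N$ form a $\gamma$-sketch. The second property does not follow from the first. For example, it fails for the lines through the origin.

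\begin{theorem}\label{thm:lift}
Let $0<\gamma\le1$. Consider a tree of cost at most $\gamma^2\MM{p,q,k}/250$ with at most $\gamma N/2$ probes per leaf. For almost every $(X,Y)$ there is a $\gamma$-sketch such that, for every output or probe $g$ and every integer $j$, the limit of $t^{-j}g$ as $t\to0^+$ exists in $[-\infty,\infty]$ and depends only on the fiber of $U$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:regular}, for almost every $(X,Y)$ the open set $\Omega_0$ of those $U$ with $(X,Y,U)$ regular has full measure. Fix such a pair. For $U\in\Omega_0$, let $c(U)$ list the leading coefficients of all values in the tree, with $0$ for values that are off the path or identically zero. This map is analytic on $\Omega_0$. The limits in the theorem are determined by the path, the orders and $c(U)$, so we will find a $\gamma$-sketch on whose fibers these are constant.

\paragraph{Step 1: flat level sets of small codimension.} Let $F(z,U)=\inprod{z,c(U)}$, a function of both $z$ and $U$. The rank of its Hessian is locally constant outside a set of measure zero. By Fubini's theorem we can fix $z$ so that, for almost every $U$, this rank is constant near $(z,U)$. Put
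$$\Phi(U)=\nabla F(z,U)=\Big(c(U),\ \sum_lz_l\nabla c_l(U)\Big).$$
Let $\Omega\subseteq\Omega_0$ be the set where the Jacobian $\Phi'$ has its maximum rank over the connected component. It is open and has full measure. For $U\in\Omega$ let $K(U)=\ker\Phi'(U)$.

Let $W$ be as in Lemma~\ref{lem:rank}. Then $\br(\mathcal T_W)\le9\gamma^2\MM{p,q,k}/250$, so $\dim W<\gamma N/2$ by Lemma~\ref{lem:borel}. The orthogonal complement of $K(U)$ is spanned by $W$ and the gradients of the leading coefficients of the probes. So $K(U)$ has codimension less than $\gamma N$.

We claim that for each $U\in\Omega$,
\begin{equation}\label{eq:flat}
\Phi\text{ is constant on a neighborhood of }U\text{ in }U+K(U).
\end{equation}
First suppose that $\nabla^2F$ has constant rank near $(z,U)$. Locally the image of $\nabla F$ is then a manifold $\Sigma$, and the level set over a point $x\in\Sigma$ is a connected manifold. At each of its points, the level set has tangent space $\ker\nabla^2F=(\mathrm{range}\,\nabla^2F)^\perp=(T_x\Sigma)^\perp$. This space does not vary along the level set, which is therefore an open piece of an affine subspace. Intersecting with $\{z\}\times\R^N$ shows that the level set of $\Phi$ is affine near $U$. Its tangent space is $K(U)$, so \eqref{eq:flat} holds on a dense subset of $\Omega$.

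The projection $P(U)$ onto $K(U)$ is analytic on $\Omega$, so $\Phi(U+P(U)w)-\Phi(U)$ is analytic in $(U,w)$ for small $w$. It vanishes identically in $w$ for a dense set of $U$, and hence for all $U\in\Omega$. This proves \eqref{eq:flat}.

\paragraph{Step 2: the level sets extend to fibers.} By \eqref{eq:flat} and Lemma~\ref{lem:cont}, the entire affine subspace $U+K(U)$ lies in $\Omega_0$, and the path, the orders and $c$ are constant on it. By analyticity so is $\Phi$.

Fix a point of $\Omega$ and let $M$ be the rank of $\Phi'$ there. Choose $M$ coordinates of $\Phi$ with independent gradients at this point, and call the resulting map $\phi$. On a small ball $\mathcal Y\subseteq\R^M$ choose an analytic map $b:\mathcal Y\to\Omega$ through this point with $\phi(b(y))=y$. Also choose analytic matrices $E(y)$ and $E_\perp(y)$ whose columns are orthonormal bases of $K(b(y))$ and of its orthogonal complement. Define
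$$\Gamma(y,u)=b(y)+E(y)u,\qquad y\in\mathcal Y,\ u\in\R^{N-M}.$$
Then $\phi(\Gamma(y,u))=y$ for all $y$ and $u$. So $\Gamma$ is injective, and at the point $\Gamma(y,u)$ we have
\begin{equation}\label{eq:chart}
\phi'\,\partial_y\Gamma=I_M,\qquad\phi'E=0.
\end{equation}
In particular $\Phi'$ has rank $M$ at $\Gamma(y,u)$. Hence this point lies in $\Omega$, and $K(\Gamma(y,u))=K(b(y))$. The subspaces $U+K(U)$ therefore partition $\Omega$. They are our fibers.

\paragraph{Step 3: the conditional law.} Up to sign, the Jacobian determinant of $\Gamma$ is
$$J(y,u)=\det\big(E_\perp(y)^T\,\partial_y\Gamma(y,u)\big),$$
which is a polynomial in $u$. By \eqref{eq:chart} we have $\phi'=\phi'E_\perp E_\perp^T$, and so
\begin{equation}\label{eq:unit}
\det\big(\phi'(\Gamma(y,u))\,E_\perp(y)\big)\cdot J(y,u)=1.
\end{equation}
Fix $y$ and a {\em complex} vector $u$. By Lemma~\ref{lem:cont}, the map $c$, and with it $\phi'$, continues holomorphically along the segment from $b(y)$ to $b(y)+E(y)u$. Equation \eqref{eq:unit} holds for complex arguments near $0$, so it persists along this segment, and $J(y,u)\neq0$. A polynomial with no complex zeros is constant. Thus $J(y,u)=J(y)$.

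We conclude that $\Gamma$ is a diffeomorphism onto an open union of fibers. In its coordinates the Gaussian density is proportional to $|J(y)|\exp(-\|b(y)+E(y)u\|^2/2)$. Conditioned on $y$, this is the standard Gaussian measure on the fiber. Countably many such open sets cover $\Omega$, which finishes the proof.
\end{proof}

Randomized algorithms are handled by averaging.

\begin{corollary}\label{cor:lift}
Consider an algorithm whose trees satisfy the hypotheses of Theorem~\ref{thm:lift}, and which succeeds at some task with probability at least $1-\delta$ for all $X,Y,U,t$. Let $\eps>0$. Then we can fix one of its trees and matrices $X,Y$ with $\|Y\|^2\le\eps$ so that the conclusion of Theorem~\ref{thm:lift} holds, and a standard Gaussian $U$ is {\em good} with probability at least $1-\delta$. Here $U$ is good if it lies in a fiber and the tree succeeds for a sequence of values $t\to0$.
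\end{corollary}
\begin{proof}
Draw the tree at random, draw $X$ and $U$ from the standard Gaussian distribution, and draw $Y$ uniformly subject to $\|Y\|^2\le\eps$. By Fatou's lemma, with probability at least $1-\delta$ the tree succeeds for infinitely many $t\in\{1,1/2,1/3,\ldots\}$. Fix a tree for which this remains true. The pairs $(X,Y)$ for which it still remains true have positive measure, so Theorem~\ref{thm:lift} applies to one of them.
\end{proof}

Our hard inputs are all built from the $(q+p)\times(q+k)$ matrix
$$A_t=\begin{pmatrix}t^{-2}I_q&t^{-2}Y\\X&Z\end{pmatrix},$$
whose entries a tree computes at no cost. For $F=(F_1;F_2)$, where $F_1$ has $q$ rows and $F_2$ has $k$ rows,
\begin{equation}\label{eq:At}
A_tF=\big(t^{-2}w;\ Xw+tUF_2\big),\qquad\text{where }w=F_1+YF_2 .
\end{equation}

\section{Dimension lower bound}\label{sec:dim}

We first show that a sketch cannot estimate many norms of a Gaussian vector at once. The proof is the second moment method for mixtures \cite{IS03}, applied inside a single fiber.

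\begin{lemma}\label{lem:norms}
There are absolute constants $C,c>0$ such that the following holds for $\eps\le c$ and $L\ge C$. Let $\Pi_v$, indexed by a random $v$, be orthogonal projections of rank $L$ on $\R^N$ with $\E_v\Pi_v=(L/N)I$. Put
$$\psi(\alpha)=\sup_{\|x\|=1}\E_v e^{\alpha\|\Pi_vx\|^2}-1 .$$
Let $U\in\R^N$ be standard Gaussian, and let the numbers $a_v$ depend only on the fiber of $U$ in a $(1/4)$-sketch. Let $\mathcal F$ be the event that $(1-\eps)\|\Pi_vU\|^2\le a_v\le(1+\eps)\|\Pi_vU\|^2$ fails for some $v$. Then
$$\Pr(\mathcal F)\ge\min\Big\{\frac12,\ \frac1{60\,\psi(C(\eps^2L+1))}\Big\}.$$
\end{lemma}
\begin{proof}
Since $N=\E\|U\|^2=\E\|U_0\|^2+\E\dim K$, we have $\E\|U_0\|^2\le N/4$. So with probability at least $3/4$ the fiber $U_0+K$ has $\|U_0\|^2\le N$. Fix such a fiber, and let $\mu$ be the standard Gaussian measure on it. Let $P$ be the projection onto $K$, and put $Q_v=P\Pi_vP$.

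Let $\mathcal G$ be the set of $v$ with $\tr Q_v\ge L/2$ and $\|\Pi_vU_0\|^2\le4L$. We have $\tr Q_v\le L$, $\E_v(L-\tr Q_v)\le L/4$ and $\E_v\|\Pi_vU_0\|^2\le L$. By Markov's inequality, $\Pr(v\in\mathcal G)\ge1/4$.

Put $\sigma=600(\eps+L^{-1/2})$, which we may assume is at most $1/2$. Let $\mu_v$ be the Gaussian measure on the fiber with mean $U_0$ and covariance $P+\sigma Q_v$. Fix $v\in\mathcal G$ and let $f=\|\Pi_vU\|^2$. Under $\mu$ its mean is $\bar f=\|\Pi_vU_0\|^2+\tr Q_v\le5L$. Under $\mu_v$ its mean is $\bar f+\sigma\tr Q_v^2\ge\bar f+\sigma L/4$, because $Q_v$ has rank at most $L$. Under either measure $\Pi_vU$ has covariance at most $2I$ on an $L$-dimensional space, so $\Var f\le8L+8\|\Pi_vU_0\|^2\le40L$. Thus under either measure $f$ is within $70\sqrt L$ of its mean with probability at least $0.99$.

Suppose $\mu(\mathcal F)\le2/3$. Then some point outside $\mathcal F$ has $f\le\bar f+70\sqrt L\le6L$. Since $a_v$ is constant on the fiber, the values of $f$ at any two points outside $\mathcal F$ are within a factor $1+3\eps$. So $f\le\bar f+70\sqrt L+18\eps L$ everywhere outside $\mathcal F$. By the choice of $\sigma$ this gives $\mu_v(\mathcal F)\ge0.99$ for every $v\in\mathcal G$.

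Let $\Lambda$ be the average of the density $d\mu_v/d\mu$ over $v\in\mathcal G$. A Gaussian integral gives
$$\E_\mu\Big[\frac{d\mu_v}{d\mu}\frac{d\mu_w}{d\mu}\Big]=\det(I-\sigma^2Q_vQ_w)^{-1/2}\le e^{\sigma^2\tr(Q_vQ_w)}=e^{\sigma^2\tr(Q_v\Pi_w)},$$
where we used that the eigenvalues of $\sigma^2Q_vQ_w$ lie in $[0,1/4]$. The matrix $Q_v/L$ is a convex combination of $0$ and matrices $xx^T$ with $\|x\|=1$. So Jensen's inequality gives $\E_we^{\sigma^2\tr(Q_v\Pi_w)}-1\le\psi(\sigma^2L)$. Conditioning on $w\in\mathcal G$ increases the left side by a factor of at most $4$, and hence $\Var_\mu\Lambda\le4\psi(\sigma^2L)$. By Cauchy-Schwarz,
$$0.99-\tfrac23\le\E_\mu\big[(\Lambda-1)\mathbf 1_{\mathcal F}\big]\le\sqrt{4\psi(\sigma^2L)\,\mu(\mathcal F)} .$$
In all cases, then, $\mu(\mathcal F)\ge\min\{2/3,\ 1/(40\psi(\sigma^2L))\}$. Multiplying by $3/4$ and using $\sigma^2L\le C(\eps^2L+1)$ proves the lemma.
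\end{proof}

We can now lift the dimension bound of \cite{NN14} to arbitrary algorithms.

\begin{theorem}\label{thm:embed}
There is an absolute constant $c>0$ such that the following holds. Let $\nu=\min\{n,(d+\log(1/\delta))/\eps^2\}$ and $d\le m\le c\nu$. Suppose that for every $A\in\R^{n\times d}$, with probability at least $1-\delta$, an algorithm outputs
\begin{enumerate}
\item[(a)] a matrix $B\in\R^{m\times d}$ satisfying \eqref{eq:se}, or
\item[(b)] a matrix $S\in\R^{d\times d}$ with $(1-\eps)A^TA\preceq S\preceq(1+\eps)A^TA$.
\end{enumerate}
Then its cost is $\Omega(\MM{\nu,d,d})$.
\end{theorem}
\begin{proof}
Let $k=\lfloor d/2\rfloor$, $q=d-k$ and $p=\lfloor c_1\nu\rfloor$, for a small absolute constant $c_1$, and let $c=c_1/16$. Then $p\ge8m$ and $p+q\le n$. Since $\MM{p,q,k}=\Omega(\MM{\nu,d,d})$, it suffices to rule out cost at most $\MM{p,q,k}/4000$.

Run the algorithm on $A_t$, padded with zero rows. Let $R=(-Y;I_k)$. By \eqref{eq:At},
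\begin{equation}\label{eq:reveal}
\|A_tRv\|=t\|Uv\|\qquad\text{for all }v\in\R^k.
\end{equation}
As probes take the entries of $BR$ in case (a), and those of $R^TSR$ in case (b). There are at most $mk\le N/8$ of them, so Corollary~\ref{cor:lift} applies with $\gamma=1/4$.

If $U$ is good, then by \eqref{eq:reveal} the matrix $t^{-1}BR$, respectively $t^{-2}R^TSR$, is bounded along a sequence $t\to0$. Its limit $V$ is therefore finite, and it depends only on the fiber. For a unit vector $v$ put $a_v=\|Vv\|^2$ in case (a) and $a_v=v^TVv$ in case (b). Put $a_v=0$ on fibers where the limit is not finite. With probability at least $1-\delta$ we then have $a_v=(1\pm3\eps)\|Uv\|^2$ for all $v$.

Apply Lemma~\ref{lem:norms} with $v$ uniform on the unit sphere of $\R^k$ and $\Pi_vU=Uvv^T$, so that $L=p$. It gives
\begin{equation}\label{eq:deltalb}
\delta\ge\min\Big\{\frac12,\ \frac1{60\,\psi(\alpha)}\Big\},\qquad\text{where }\alpha=C(9\eps^2p+1)\le9Cc_1(d+\log(1/\delta))+C .
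\end{equation}
Clearly $\psi(\alpha)\le e^\alpha$. Moreover, if $\|x\|_F=1$ then $\|xv\|^2$ is a convex combination of the squared coordinates of $v$ in some orthonormal basis. The even moments of $\sqrt k\,v_1$ are at most those of a standard Gaussian. So for $\alpha\le k/4$,
$$\psi(\alpha)\le\E e^{\alpha v_1^2}-1\le(1-2\alpha/k)^{-1/2}-1\le2\alpha/k .$$
We split into two cases, with $c_1$ small and $d$ large.

\paragraph{Case 1 ($\log(1/\delta)\le d$):} Here $\alpha\le k/60$, so $\psi(\alpha)\le1/30$. Then \eqref{eq:deltalb} gives $\delta\ge1/2$, a contradiction.

\paragraph{Case 2 ($\log(1/\delta)>d$):} Here $\alpha\le\frac12\log(1/\delta)$, so \eqref{eq:deltalb} gives $\delta\ge\sqrt\delta/60$. This contradicts $\delta<e^{-d}$.
\end{proof}

For the matching upper bound, apply an OSE with $O(\nu)$ rows and form $S=(\Pi A)^T(\Pi A)$, which is one product of the shape in the theorem. A Cholesky factorization of $S$, in $d^{\omega+o(1)}$ further operations, gives an embedding with $d$ rows.

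\section{Leverage score lower bound}\label{sec:lev}

If $A$ has full column rank and rows $a_1^T,\ldots,a_n^T$, its $i$th {\em leverage score} is $\ell_i=a_i^T(A^TA)^{-1}a_i$. The scores do not change when $A$ is multiplied on the right by an invertible matrix.

\begin{theorem}\label{thm:lev}
Let $n\ge2d$ and $\nu=\min\{d,\ \eps^{-2}\log(n/\delta)\}$. Suppose that for every $A\in\R^{n\times d}$ of rank $d$, with probability at least $1-\delta$, an algorithm outputs numbers $\tilde\ell_i$ with $(1-\eps)\ell_i\le\tilde\ell_i\le(1+\eps)\ell_i$ for all $i$. Then its cost is $\Omega(\MM{n,d,\nu})$.
\end{theorem}
\begin{proof}
Let $k=\lfloor c_1\nu\rfloor$ for a small absolute constant $c_1$, and let $q=d-k$ and $p=n-d$. Our standing assumptions on $\eps$ and $d$ make $k$ larger than any given constant. Since $\MM{p,q,k}=\Omega(\MM{n,d,\nu})$, it suffices to rule out cost at most $\MM{p,q,k}/4000$.

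Let $A$ be $A_t$ with the $k$ rows $(0\ \ I_k)$ appended. Then
$$A\begin{pmatrix}t^2I_q&-Y\\0&I_k\end{pmatrix}=\begin{pmatrix}I_q&0\\t^2X&tU\\0&I_k\end{pmatrix}.$$
The Gram matrix of the right side tends to $I_d$ as $t\to0$. So for $1\le i\le p$ we have $t^{-2}\ell_{q+i}\to\|u_i\|^2$, where $u_i$ is the $i$th row of $U$.

Apply Corollary~\ref{cor:lift} with $\gamma=1/4$ and no probes. The limits $a_i=\lim t^{-2}\tilde\ell_{q+i}$ depend only on the fiber, and we replace infinite limits by $0$. For good $U$ they satisfy $a_i=(1\pm\eps)\|u_i\|^2$ for all $i$.

Now use Lemma~\ref{lem:norms} with $\Pi_i$ the projection onto a uniformly random row, so that $L=k$. Since $e^{\alpha y}-1\le ye^\alpha$ for $y\in[0,1]$, we have $\psi(\alpha)\le e^\alpha/p$. For $c_1$ small and $n$ large, $C(\eps^2k+1)\le\frac12\log(n/\delta)$. As $p\ge n/2$, the lemma gives $\delta\ge\min\{1/2,\sqrt{n\delta}/120\}$. This is false for large $n$.
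\end{proof}

For constant $\delta$, the standard algorithm \cite{SS11,LMP13} takes $O(\eps^{-2}\log n)$ random vectors, solves a least squares problem for each by preconditioned iteration, and multiplies $A$ by the solutions. This uses $O(\log(d/\eps))$ products of the shape in Theorem~\ref{thm:lev}, and $O(\nnz(A))+d^{\omega+o(1)}$ operations to build the preconditioner \cite{CDDR24}. When $\nu=d$ the scores can instead be computed exactly. So for dense inputs the theorem gives the right exponent, apart from the additive cost of the preconditioner.

\section{Regression and low rank approximation lower bounds}\label{sec:apps}

Both remaining problems force the algorithm to find a matrix correlated with the fluctuation $\Delta=U^TU-pI_k$. We first show that a sketch cannot do this.

\begin{lemma}\label{lem:corr}
Let $p\ge k\ge C/\gamma$, and let $U\in\R^{p\times k}$ be standard Gaussian. Let $D$ be a symmetric $k\times k$ matrix with $\|D\|_F\le1$ that depends only on the fiber of $U$ in a $\gamma$-sketch. Then
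$$\Pr\big(|\inprod{D,\Delta}|\ge6k\sqrt{\gamma p}\big)\le1/12 .$$
\end{lemma}
\begin{proof}
For a symmetric $k\times k$ matrix $S$, let $\bar S$ be the self-adjoint operator $U\mapsto US$ on $\R^N$. Then $\inprod{S,U^TU}=\inprod{U,\bar SU}$ and $\|\bar S\|_F^2=p\|S\|_F^2$. Let $P$ be the projection onto the direction $K$ of the fiber. The formula for the variance of a Gaussian quadratic form gives
\begin{equation}\label{eq:var}
\Var\big(\inprod{S,\Delta}\mid\text{fiber}\big)=2\|P\bar SP\|_F^2+4\|P(U_0S)\|_F^2 .
\end{equation}
Let $S$ range over an orthonormal basis of the symmetric matrices, so that $\sum_SS^2=\frac{k+1}2I$. Without conditioning, the same formula gives $\E\|\Delta\|_F^2=(k+1)N$. Since $\|P\bar SP\|_F^2\ge\|\bar S\|_F^2-2\|\bar S(I-P)\|_F^2$, the conditional variances \eqref{eq:var} sum to at least $(k+1)(N-2\gamma N)$. By the law of total variance,
$$\E\big\|\E[\Delta\mid\text{fiber}]\big\|_F^2\le2\gamma(k+1)N .$$
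Next, \eqref{eq:var} with $S=D$ is at most $2p+4\|U_0\|^2$, where $\|\cdot\|$ is the operator norm. As $U_0=\E[U\mid\text{fiber}]$, Jensen's inequality gives $\E\|U_0\|^2\le\E\|U\|^2=O(p)$. Altogether
$$\E\inprod{D,\Delta}^2\le2\gamma pk(k+1)+O(p)\le3\gamma pk^2,$$
and Markov's inequality finishes the proof.
\end{proof}

For the rest of the section let $\gamma=10^{-6}$, $k=2h$ with $h$ large, and $p\ge16h$. Split $U=(U_1\ \ U_2)$ into two blocks of $h$ columns, and split $Y$ in the same way. Let $Q$ have orthonormal columns spanning the range of $U_1$. Then $G=Q^TU_2$ is an $h\times h$ standard Gaussian matrix. The singular values of an $a\times b$ standard Gaussian matrix with $a\ge b$ lie in $[\sqrt a-\sqrt b-x,\ \sqrt a+\sqrt b+x]$ with probability at least $1-2e^{-x^2/2}$ \cite{DS01}. Together with Chebyshev's inequality this shows that, with probability at least $9/10$,
\begin{equation}\label{eq:typical}
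\sigma_{\min}(U_1)\ge\tfrac12\sqrt p,\qquad\|G\|_F^2\ge\tfrac12h^2,\qquad\|G\|\le3\sqrt h,\qquad\|U\|_F^2\le pk+10\sqrt{pk}\le2pk .
\end{equation}

In both proofs below we assume that the cost is at most $\gamma^2\MM{p,q,k}/250$, and apply Corollary~\ref{cor:lift} with $\delta=1/3$ and no probes. With probability more than $1/2$, the matrix $U$ is then good and satisfies \eqref{eq:typical}. We construct $D$ as in Lemma~\ref{lem:corr} with $|\inprod{D,\Delta}|\ge k\sqrt p/70$ for every such $U$, which contradicts that lemma. On fibers where the construction is undefined we take $D=0$.

We will also use a consequence of \eqref{eq:At}. For fixed $X$, $Y$ and $U$, if $\|A_tF\|_F=O(t)$ along a sequence $t\to0$, then along this sequence
\begin{equation}\label{eq:limit}
F_1+YF_2=O(t^3)\qquad\text{and}\qquad\|UF_2\|_F\le t^{-1}\|A_tF\|_F+O(t^2).
\end{equation}

\subsection{Lower bound for regression}

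\begin{theorem}\label{thm:reg}
Let $n\ge Cd$ and $\nu=\min\{n,d/\eps\}$. Suppose that for all $A,B\in\R^{n\times d}$, with probability at least $2/3$, an algorithm outputs $S\in\R^{d\times d}$ with $\|AS-B\|_F\le(1+\eps)\min_{S'}\|AS'-B\|_F$. Then its cost is $\Omega(\MM{\nu,d,d})$.
\end{theorem}
\begin{proof}
Let $h=\lfloor d/2\rfloor$, $q=d-h$ and $p=\lfloor\nu/144\rfloor$, so that $16h\le p\le h/(48\eps)$. Let $A$ consist of the first $d$ columns of $A_t$ and $B$ of the last $h$, both padded with zeros to size $n\times d$.

Write the first $h$ columns of the output as $(S_1;S_2)$, where $S_1$ has $q$ rows. They have residual $A_tF$ with $F=(S_1;S_2;-I_h)$, and the remaining columns can only add to the error. Choosing $S_1=Y_2-Y_1S_2$ in \eqref{eq:At} shows that the square of the optimum is at most
$$t^2\min_{S_2}\|U_1S_2-U_2\|_F^2=t^2\big(\|U_2\|_F^2-\|G\|_F^2\big).$$

Let $U$ be good and satisfy \eqref{eq:typical}. By \eqref{eq:limit}, $S_2$ is bounded along a sequence $t\to0$. Its limit $\hat S$ depends only on the fiber, and
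$$\|U_1\hat S-U_2\|_F^2\le(1+\eps)^2\big(\|U_2\|_F^2-\|G\|_F^2\big)\le\|U_2\|_F^2-\tfrac12h^2+12\eps ph\le\|U_2\|_F^2-\tfrac14h^2 .$$
In particular $\hat S\ne0$. Expanding the left side,
$$2\langle\hat S,U_1^TU_2\rangle\ge\|U_1\hat S\|_F^2+\tfrac14h^2\ge\tfrac14p\|\hat S\|_F^2+\tfrac14h^2\ge\tfrac12h\sqrt p\,\|\hat S\|_F .$$
Therefore
$$D=\frac1{\sqrt2\,\|\hat S\|_F}\begin{pmatrix}0&\hat S\\\hat S^T&0\end{pmatrix}$$
satisfies $\inprod{D,\Delta}\ge k\sqrt p/6$, as required.
\end{proof}

This is matched by sketching $A$ and $B$ to $O(d/\eps)$ rows \cite{CW09} and solving the normal equations of the sketched problem.

\subsection{Lower bound for low rank approximation}

\begin{theorem}\label{thm:lra}
Let $n\ge Cr$, $d\ge3r/2$ and $\nu=\min\{n,r/\eps^2\}$. Suppose that for every $A\in\R^{n\times d}$, with probability at least $2/3$, an algorithm outputs $V\in\R^{d\times r}$ with orthonormal columns such that
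$$\|A-AVV^T\|_F\le(1+\eps)\min_{\mathrm{rank}(A')\le r}\|A-A'\|_F .$$
Then its cost is $\Omega(\MM{\nu,r,r})$.
\end{theorem}
\begin{proof}
Let $h=\lfloor r/2\rfloor$, $q=r-h$ and $p=\lfloor c_1\nu\rfloor$ for a small absolute constant $c_1$. Then $A_t$ has $r+h\le d$ columns. Let $A$ be $A_t$ padded with zeros to size $n\times d$, and let $U$ be good and satisfy \eqref{eq:typical}.

We first bound the optimum. Choose an orthogonal matrix $O$ with $\inprod{O,U_1^TU_2}=\|U_1^TU_2\|_*$, and put $C_0=(O;-I_h)/\sqrt2$, which has orthonormal columns. By \eqref{eq:typical},
$$\|U_1^TU_2\|_*\ge\sigma_{\min}(U_1)\,\|G\|_*\ge\sigma_{\min}(U_1)\,\|G\|_F^2/\|G\|\ge h^{3/2}\sqrt p/12 .$$
Hence
$$\beta:=\|UC_0\|_F^2=\tfrac12\|U\|_F^2-\|U_1^TU_2\|_*\le ph+5\sqrt{pk}-h^{3/2}\sqrt p/12,$$
and also $\beta\le pk$. The map $x\mapsto(-Y;I_k)C_0x$ does not decrease norms, and $\|A_t(-Y;I_k)C_0\|_F^2=t^2\beta$. So the squares of the $h$ smallest singular values of $A_t$ sum to at most $t^2\beta$. This sum is the square of the optimum.

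Now let $F=(F_1;F_2)$ consist of the first $r+h$ rows of the projection $I_d-VV^T$. Then $\|A-AVV^T\|_F=\|A_tF\|_F$, $\|F\|\le1$ and $\|F\|_F^2\ge(r+h)-r=h$. The entries of $V$ are bounded along the sequence on which the tree succeeds. So $V$, and with it $F$, has a finite limit that depends only on the fiber. Let $\hat F$ be the limit of $F$, and put $\hat D=\hat F_2\hat F_2^T$. Then $0\preceq\hat D\preceq I_k$.

By \eqref{eq:limit} we have $\hat F_1=-Y\hat F_2$. Since $\|Y\|^2\le\eps$, this gives $\tr\hat D\ge h/(1+\eps)\ge h-\eps h$. Also by \eqref{eq:limit},
$$\langle\hat D,U^TU\rangle=\|U\hat F_2\|_F^2\le(1+\eps)^2\beta\le\beta+6\eps ph .$$
Therefore
$$\langle\hat D,\Delta\rangle\le5\sqrt{pk}+7\eps ph-h^{3/2}\sqrt p/12\le-h^{3/2}\sqrt p/24,$$
where the last step uses $\eps^2p\le c_1r$, with $c_1$ small and $h$ large. So $D=\hat D/\sqrt k$ has $\|D\|_F\le1$ and $|\inprod{D,\Delta}|\ge k\sqrt p/70$, as required.
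\end{proof}

When $d=O(r)$, an OSE with $O(r/\eps^2)$ rows preserves the error of every projection up to $1\pm\eps$. It thus reduces the problem to one product of the shape in Theorem~\ref{thm:lra}, followed by a $d\times d$ eigenvalue problem.

\begin{thebibliography}{MNSUW18}

\bibitem[And22]{And22}
R.~Andrews. On matrix multiplication and polynomial identity testing. In {\em FOCS}, 2022. arXiv:2208.01078.

\bibitem[AF22]{AF22}
R.~Andrews and M.~A. Forbes. Ideals, determinants, and straightening: proving and using lower bounds for polynomial ideals. In {\em STOC}, 2022.

\bibitem[BV21]{BV21}
M.~Bafna and N.~Vyas. Optimal fine-grained hardness of approximation of linear equations. In {\em ICALP}, 2021.

\bibitem[BS83]{BS83}
W.~Baur and V.~Strassen. The complexity of partial derivatives. {\em Theoret. Comput. Sci.}, 22:317--330, 1983.

\bibitem[Bor91]{Bor91}
A.~Borel. {\em Linear Algebraic Groups}. Springer, second edition, 1991.

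\bibitem[BCS97]{BCS97}
P.~B\"urgisser, M.~Clausen, and M.~A. Shokrollahi. {\em Algebraic Complexity Theory}. Springer, 1997.

\bibitem[BKL91]{BKL91}
P.~B\"urgisser, M.~Karpinski, and T.~Lickteig. Some computational problems of linear algebra as hard as matrix multiplication. {\em Comput. Complexity}, 1:131--155, 1991.

\bibitem[Che26]{Che26}
X.~Chen. Deterministic verification and computation of real matrix products have the same arithmetic exponent. arXiv:2611.34814, 2026.

\bibitem[CDDR24]{CDDR24}
S.~Chenakkod, M.~Derezi\'nski, X.~Dong, and M.~Rudelson. Optimal embedding dimension for sparse subspace embeddings. In {\em STOC}, 2024. arXiv:2311.10680.

\bibitem[CSWZ23]{CSWZ23}
Y.~Cherapanamjeri, S.~Silwal, D.~P. Woodruff, and S.~Zhou. Optimal algorithms for linear algebra in the current matrix multiplication time. In {\em SODA}, 2023.

\bibitem[CW09]{CW09}
K.~L. Clarkson and D.~P. Woodruff. Numerical linear algebra in the streaming model. In {\em STOC}, 2009.

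\bibitem[CW13]{CW13}
K.~L. Clarkson and D.~P. Woodruff. Low rank approximation and regression in input sparsity time. In {\em STOC}, 2013.

\bibitem[DS01]{DS01}
K.~R. Davidson and S.~J. Szarek. Local operator theory, random matrices and Banach spaces. In {\em Handbook of the Geometry of Banach Spaces}, volume~1. North-Holland, 2001.

\bibitem[DMMW12]{DMMW12}
P.~Drineas, M.~Magdon-Ismail, M.~W. Mahoney, and D.~P. Woodruff. Fast approximation of matrix coherence and statistical leverage. {\em J. Mach. Learn. Res.}, 13, 2012.

\bibitem[DKS23]{DKS23}
R.~V. Dwaraknath, I.~Karmarkar, and A.~Sidford. Towards optimal effective resistance estimation. In {\em NeurIPS}, 2023.

\bibitem[HN59]{HN59}
P.~Hartman and L.~Nirenberg. On spherical image maps whose Jacobians do not change sign. {\em Amer. J. Math.}, 81:901--920, 1959.

\bibitem[Hei26]{Hei26}
D.~Heidary. SparseStack is an optimal oblivious subspace embedding. arXiv:2609.02978, 2026.

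\bibitem[IS03]{IS03}
Yu.~I. Ingster and I.~A. Suslina. {\em Nonparametric Goodness-of-Fit Testing Under Gaussian Models}. Springer, 2003.

\bibitem[LM17]{LM17}
J.~M. Landsberg and M.~Micha{\l}ek. On the geometry of border rank decompositions for matrix multiplication and other tensors with symmetry. {\em SIAM J. Appl. Algebra Geom.}, 1, 2017.

\bibitem[LMP13]{LMP13}
M.~Li, G.~L. Miller, and R.~Peng. Iterative row sampling. In {\em FOCS}, 2013.

\bibitem[LNW14]{LNW14}
Y.~Li, H.~L. Nguyen, and D.~P. Woodruff. Turnstile streaming algorithms might as well be linear sketches. In {\em STOC}, 2014.

\bibitem[LW16]{LW16}
Y.~Li and D.~P. Woodruff. Tight bounds for sketching the operator norm, Schatten norms, and subspace embeddings. In {\em APPROX/RANDOM}, 2016.

\bibitem[MNSUW18]{MNSUW18}
C.~Musco, P.~Netrapalli, A.~Sidford, S.~Ubaru, and D.~P. Woodruff. Spectrum approximation beyond fast matrix multiplication: algorithms and hardness. In {\em ITCS}, 2018.

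\bibitem[NN14]{NN14}
J.~Nelson and H.~L. Nguyen. Lower bounds for oblivious subspace embeddings. In {\em ICALP}, 2014. arXiv:1308.3280.

\bibitem[Sar06]{Sar06}
T.~Sarl\'os. Improved approximation algorithms for large matrices via random projections. In {\em FOCS}, 2006.

\bibitem[SS11]{SS11}
D.~A. Spielman and N.~Srivastava. Graph sparsification by effective resistances. {\em SIAM J. Comput.}, 40(6), 2011.

\bibitem[Yan26]{Yan26}
Y.~Yang. Subspace embeddings with the rerandomized SRHT. arXiv:2609.13946, 2026.

\end{thebibliography}

\end{document}
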